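\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\uhr}{\!\upharpoonright\!}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\supp}{supp}

\title[Unions of analytic sets of uniqueness]{Two analytic sets of uniqueness can cover a set of multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a compact set of multiplicity $K$ for trigonometric series such that, relative to a fixed parameter, every set of multiplicity contained in $K$ has points of all sufficiently large Turing degrees. As a result, the union problem for sets of uniqueness has a negative answer for analytic sets in G\"odel's $L$. A positive answer for analytic and coanalytic sets implies that every real has a sharp, and a positive answer for Borel sets cannot be proved in Zermelo set theory with choice.
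\end{abstract}

\maketitle

\section{Introduction}

A subset $E$ of the circle $\T=\mathbb{R}/2\pi\Z$ is a \emph{set of uniqueness}, or \emph{$U$-set}, if the zero series is the only trigonometric series that converges to $0$ at every point outside $E$. Otherwise it is a \emph{set of multiplicity}, or \emph{$M$-set}. Countable sets are $U$-sets, while some closed null sets are $M$-sets. The basic closure property of the subject is the following.

\begin{theorem}[Bary~\cite{Bary}]
A countable union of closed $U$-sets is a $U$-set.
\end{theorem}

The \emph{union problem} asks how far the word ``closed'' can be weakened, even for a union of two sets. It goes back to Bary, and is usually stated for Borel sets; see \cite{KL,Kechris} for its history. Kholshchevnikova~\cite{Kh} and Carlet and Debs~\cite{CD} extended Bary's theorem to some further cases, including that of two disjoint $G_\delta$ sets.

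Some hypothesis is necessary. The set where a given series fails to converge to $0$ is Borel, so every $M$-set contains a Borel $M$-set, and hence a perfect set. Splitting the circle into two Bernstein sets therefore gives a counterexample, and under $V=L$ the pieces can be made $\Delta^1_2$. This method cannot reach the analytic sets, since an analytic set with no perfect subset is countable. For two coanalytic sets, the separation theorem reduces the problem to the Borel case.

The analytic sets are thus the first class for which the question differs from the Borel one. The nearest known results point to a positive answer. For sets of \emph{extended} uniqueness, where one considers only Fourier series of measures, the union theorem does hold for analytic sets. Debs and Saint Raymond~\cite{DSR} even showed that such a set is covered by countably many closed ones.

We show that ZFC does not prove the union theorem for two analytic $U$-sets, and that the Borel case has no positive solution within the usual framework of classical analysis. Write ZC for Zermelo set theory with the axiom of choice.

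\begin{theorem}\label{thm:union}
There is a compact $M$-set $K$ such that:
\begin{enumerate}
\item If $V=L$, then $K$ is the union of two analytic $U$-sets; and
\item If some real has no sharp, then $K$ is the union of an analytic $U$-set and a coanalytic $U$-set.
\end{enumerate}
Moreover, \textup{ZC} does not prove that the union of two disjoint Borel $U$-sets is a $U$-set.
\end{theorem}

\begin{proof}
Let $K$ and $p$ be given by our main result, Theorem~\ref{thm:main}. For a Turing-invariant $\mathcal{A}\subseteq 2^\omega$, let $K_{\mathcal A}=\{x\in K: x\oplus p\in\mathcal A\}$. This set is Borel, analytic or coanalytic if $\mathcal A$ is. By Theorem~\ref{thm:main}, it is a $U$-set unless $\mathcal A$ contains a cone.

For (1), take the complements of the two sets in Proposition~\ref{prop:L}. For (2), take an analytic $\mathcal A$ as in Fact~\ref{fact:cones}(1), together with its complement. Finally, the proof of Theorem~\ref{thm:main} is carried out in ZC. So over ZC, the union theorem for two disjoint Borel sets implies that every Turing-invariant Borel set contains or is disjoint from a cone. Now apply Fact~\ref{fact:cones}(2).
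\end{proof}

These are results in the negative direction only. We make no claim about the Borel case in full ZFC, or about the analytic case in the presence of large cardinals. Two further consequences of the construction, which need no additional axioms, appear in Corollary~\ref{cor:zfc}.

The plan of the proof comes from Greenberg and Turetsky's work on Marstrand's projection theorem~\cite{GT}. They build, for every real $Z$, a compact set whose points carry $Z$ in a sparse sequence of digits. Sparseness keeps each of these sets large. Since a point reveals the set to which it belongs, a union over a complicated family of $Z$'s is no more complicated than the family. (A related coding is used by Miller~\cite{Miller} to build coanalytic sets in $L$.) We too write an arbitrary real into a point, one bit at each of a sparse sequence of scales. Here, however, fixed digits are of no use: prescribing infinitely many binary digits produces an $H$-set, and so a $U$-set. Furthermore, every code must be available inside every $M$-subset of $K$. So we attach the bits to functions in the Wiener algebra. The two functions that stand for the values of a bit have disjoint supports on $K$, yet are so close in norm that a pseudofunction which detects one must detect both. The analytic part of the construction builds on the Helson sets of multiplicity of K\"orner~\cite{Korner} and Kaufman~\cite{Kaufman}, and on the form given to their method by Lev and Olevskii~\cite{LO}.

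\section{Preliminaries}

For background on sets of uniqueness see \cite{KS,KL,Zygmund}. Convergence of $S\sim\sum c_ne^{inx}$ always refers to the symmetric partial sums $S_N(x)=\sum_{|n|\le N}c_ne^{inx}$.

\begin{definition}
The \emph{Wiener algebra} $A$ consists of the functions $g$ on $\T$ with $\|g\|_A=\sum|\hat g(n)|<\infty$. A \emph{pseudofunction} is a distribution $S$ with $\hat S(n)\to0$ as $|n|\to\infty$. We identify it with its Fourier series, and write $\|S\|=\sup_n|\hat S(n)|$.
\end{definition}

An unadorned norm always has this meaning, also for smooth functions. We say that something holds \emph{near} a set if it holds on an open neighbourhood of that set.

\begin{fact}\label{fact:pf}
Let $S$ be a pseudofunction and let $g\in A$.
\begin{enumerate}
\item $gS$ is a pseudofunction, $\|gS\|\le\|g\|_A\|S\|$, and $\supp gS\subseteq\supp g\cap\supp S$.
\item If $\supp S$ has at most one point, then $S=0$.
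\item (Localisation.) For closed $F$, the series $S$ converges to $0$ at every point outside $F$ if and only if $\supp S\subseteq F$.
\end{enumerate}
Also, a trigonometric series that converges on an arc is a pseudofunction (Cantor--Lebesgue).
\end{fact}

\subsection{Cones}
For background on higher computability see \cite{Sacks}. When speaking of Turing degrees, we identify $x\in\T$ with the binary expansion of $x/2\pi\in[0,1)$. A \emph{cone} is a set of the form $\{z\in2^\omega: z\ge_T q\}$.

\begin{fact}\label{fact:cones}\leavevmode
\begin{enumerate}
\item (Harrington~\cite{Harrington}; see also \cite{Sami}.) If some real has no sharp, then there is a Turing-invariant analytic set that neither contains nor is disjoint from a cone.
\item (Friedman~\cite{Friedman}.) ZC does not prove that every Turing-invariant Borel set contains or is disjoint from a cone.
\end{enumerate}
\end{fact}

The next statement is a standard kind of exercise on the constructible hierarchy.

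\begin{proposition}\label{prop:L}
If $V=L$, then there are two disjoint Turing-invariant $\Pi^1_1$ sets, each of which meets every cone.
\end{proposition}

\begin{proof}
For $y\in2^\omega$, let $\xi(y)$ be the ordinal $\xi$ with $y\in L_{\omega\xi+\omega}\setminus L_{\omega\xi}$. Limit levels of $L$ are closed under Turing reducibility, so $\xi$ is Turing-invariant. For $e<2$, let $\mathcal C_e$ be the set of $y$ such that $\omega\xi(y)<\omega_1^y$ and $\xi(y)$ has parity $e$. This condition is uniformly $\Sigma_1$ over $L_{\omega_1^y}[y]$, so $\mathcal C_e$ is $\Pi^1_1$ by the Spector--Gandy theorem.

Fix $q\in 2^\omega$. Suppose that $\lambda=\omega\xi$, and that every element of $L_\lambda$ is definable in $L_\lambda$ from a fixed finite tuple of parameters which includes $q$. Let $y$ be the theory of $L_\lambda$ with these parameters. Then $y\in L_{\lambda+\omega}$ and $y\ge_Tq$. Also $y$ computes a copy of $\lambda$, so $\lambda<\omega_1^y$. It computes a list of the reals of $L_\lambda$, so $y\notin L_\lambda$ by diagonalisation. Thus $\xi(y)=\xi$.

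One such $\lambda$ is obtained by collapsing the set of elements definable from $q$ in $L_{\omega_1}$. Then $\lambda+\omega$ is another, with $L_\lambda$ as an additional parameter. So both parities occur above $q$.
\end{proof}

\subsection{Thin sets}
Let $\mathcal H^{1/3}$ denote Hausdorff measure of dimension $1/3$. We first recall the device behind Ivashev-Musatov's thin $M$-sets~\cite{IM}.

\begin{proposition}\label{prop:thin}
For every $\eps>0$ there is a smooth $\kappa$ with $\|\kappa-1\|<\eps$ whose support is covered by finitely many arcs $J$ with $\sum|J|^{1/3}<\eps$.
\end{proposition}

\begin{proof}
Fix $Q>2/\eps$ and let $\kappa(t)=Q^{-1}\sum_{j\le Q}\phi_j(M_jt)$, where we choose $M_1,\phi_1,M_2,\phi_2,\dots$ in turn. The function $\phi_j\ge0$ is smooth, has mean $1$, and has support so short that $\phi_j(M_jt)$ contributes less than $\eps/Q$ to $\sum|J|^{1/3}$. The integer $M_{j+1}>M_j$ is so large that the Fourier coefficients of $\phi_j(M_jt)$ are below $1/Q$ in modulus at frequencies $|n|\ge M_{j+1}$. At a frequency $n\ne0$, only the terms with $M_j\le|n|$ contribute. The last of these contributes at most $1$, and the others at most $1/Q$ each. So $\|\kappa-1\|\le2/Q$.
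\end{proof}

The following proposition will supply points of divergence. It compares partial sums at two nearby points, as is done in the theory of conjugate series \cite[Ch.~XIII]{Zygmund}, and uses a partition of unity in the manner of \cite{HP}.

\begin{proposition}\label{prop:unbounded}
Let $S$ be a pseudofunction, let $g\in A$, and suppose that $F=\supp gS$ satisfies $\mathcal H^{1/3}(F)=0$. If the partial sums of $S$ are uniformly bounded on $F$, then $gS=0$.
\end{proposition}

\begin{proof}
Let $c_n=\hat S(n)$. After scaling, $|c_n|\le1$, and $|S_N|\le1$ on $F$. All implied constants below are absolute. We first show that if $\phi\in A$ is supported in an arc of length $\ell\le1$, then
\begin{equation}\label{eq:local}
\|\phi gS\|\lesssim\|\phi g\|_A\,\ell^{1/3}.
\end{equation}
Assume that $\phi gS\ne0$. After a rotation, its support is contained in $[0,h]$ and contains both $0$ and $h$, where $0<h\le\ell$. In particular $0,h\in F$. Fix once and for all a smooth $\chi_0$, supported in $(-3,3)$ and equal to $1$ on $[-1,2]$, and let $\chi(t)=\chi_0(t/h)$. Then $\phi gS=\phi g\chi S$, so it is enough to bound $\|\chi S\|$. For a fixed Schwartz function $\Psi$,
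\[
\widehat{\chi S}(k)=\sum_n h\Psi(hk-hn)\,c_n .
\]

For a summable sequence $m$, let $V(m)=\sum|m(n+1)-m(n)|$. Summation by parts, applied to the even sequence $m(n)+m(-n)$, gives
\[
\Bigl|\sum_n m(n)\bigl(c_ne^{int}+c_{-n}e^{-int}\bigr)\Bigr|\le V(m)\qquad(t\in F).
\]
Use this at $t=h$ for $m(n)e^{inh}$ and at $t=0$ for $m(n)$, and subtract. The terms $c_{-n}$ cancel, leaving
\begin{equation}\label{eq:twopoint}
\Bigl|\sum_n m(n)(e^{2inh}-1)c_n\Bigr|\le V(m)+V\bigl(m(n)e^{inh}\bigr).
\end{equation}
Let $\eps=h^{1/3}$ and
\[
W(u)=\frac{e^{-2iu}-1}{\max\{|e^{2iu}-1|,\eps\}^2},\qquad m(n)=h\Psi(hk-hn)W(hn).
\]
Both $W$ and its Lipschitz constant are $O(\eps^{-2})$, so the right side of \eqref{eq:twopoint} is $O(h\eps^{-2})=O(\eps)$. The number $W(u)(e^{2iu}-1)$ lies in $[0,1]$, and equals $1$ unless $u$ is within $O(\eps)$ of $\pi\Z$. So $\widehat{\chi S}(k)$ differs from the sum in \eqref{eq:twopoint} by at most the sum of $h|\Psi(hk-hn)|$ over those $n$ for which $hn$ is within $O(\eps)$ of $\pi\Z$. Each period contains $O(\eps/h)$ such $n$, and $\Psi$ decays rapidly, so this is $O(\eps)$ as well. This proves \eqref{eq:local}.

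Now cover $F$ by open arcs $J_1,\dots,J_r$ of nonincreasing length, with $\sum|J_k|^{1/3}$ as small as we wish. Let $\psi_k$ be the trapezoid function equal to $1$ on $J_k$ and to $0$ outside the concentric arc $3J_k$. Let
\[
\phi_k=\max\{0,\psi_1,\dots,\psi_k\}-\max\{0,\psi_1,\dots,\psi_{k-1}\}.
\]
Then $\phi_k$ vanishes outside $3J_k$, is bounded by $1$, and has Lipschitz constant $O(1/|J_k|)$. By the Cauchy--Schwarz inequality,
\[
\|\phi_k\|_A\lesssim|J_k|^{-1/2}\|\phi_k\|_{L^2}+|J_k|^{1/2}\|\phi_k'\|_{L^2}\lesssim1.
\]
Since $\sum\phi_k=1$ near $F$, \eqref{eq:local} gives $\|gS\|\lesssim\|g\|_A\sum|J_k|^{1/3}$. Hence $gS=0$.
\end{proof}

\subsection{Prescribing values}
The method of K\"orner and Kaufman confines a pseudofunction to a set on which an average of characters is close to a prescribed value. We need a version in which the value is attained exactly, on an open set. We use multi-index notation: $\sigma^\alpha=\prod\sigma_l^{\alpha_l}$ and $|\alpha|=\sum\alpha_l$.

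\begin{proposition}\label{prop:values}
Let $\Sigma$ be a finite set of rational points of $[-\frac1{10},\frac1{10}]^d$. Let $\eps>0$ and $n\in\omega$, and fix finitely many families $(h_\sigma)_{\sigma\in\Sigma}$ of smooth functions on $\T$. Then there are smooth real functions $X_1,\dots,X_d$ and smooth functions $\lambda_\sigma$, for $\sigma\in\Sigma$, such that:
\begin{enumerate}
\item $\|X_l\|_A\le2$, and $\hat X_l(k)=0$ for $|k|\le n$;
\item $(X_1,\dots,X_d)=\sigma$ near $\supp\lambda_\sigma$; and
\item For each of the given families,
\[
\Bigl\|\sum_\sigma h_\sigma\lambda_\sigma-\sum_\sigma h_\sigma\Bigr\|\le\eps+\sup_{\alpha\ne0}\,3^{|\alpha|}\Bigl\|\sum_\sigma\sigma^\alpha h_\sigma\Bigr\|.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $\gamma\in(0,1/5)$ such that $2\gamma\sum_\sigma\|h_\sigma\|<\eps$ for each of the families.

We begin with a staircase version of the cosine. Choose $a<\pi$ and a smooth $\phi\ge0$ of mean $1$, supported in $(-a,a)$, such that $|\phi-1|$ has mean less than $\gamma$. Choose a smooth real $\chi$ on $\T$ with $\chi(t)=-t$ on $[-a,a]$. For a large even $Q$, the function $u(t)=\cos(t+\chi(Qt)/Q)$ satisfies
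\[
\|u\|_A\le\exp(\|\chi\|_A/Q)<2\quad\text{and}\quad u(t+\pi)=-u(t).
\]
For $\nu<Q$, it equals $\cos(2\pi\nu/Q)$ on the arc $J_\nu$ with centre $2\pi\nu/Q$ and radius $a/Q$. Perturb $u$ slightly, keeping $\|u\|_A<2$ and $u(t+\pi)=-u(t)$, so that it is equal to a \emph{rational} constant $u_\nu$ on each $J_\nu$. Then $\hat u(0)=0$ and $\sum u_\nu=0$. The number $v=Q^{-1}\sum u_\nu^2$ is close to $1/2$, so we may assume that $|u_\nu|\le3v$.

Let $\phi_\nu$ be equal to $Q\phi(Qt)$ on $J_\nu$ and to $0$ elsewhere. It is smooth and nonnegative with mean $1$, so
\[
r=\sup\{|\hat\phi_\nu(k)|:\nu<Q,\ k\ne0\}<1.
\]
For rational $s$ with $|s|\le1/10$, let $P_s(\nu)=(1+su_\nu/v)/Q$. This is a rational probability vector, and $\sum_\nu P_s(\nu)u_\nu=s$. Since $Q^{-1}\sum\phi_\nu=\phi(Qt)$, for $k\ne0$ we have
\begin{equation}\label{eq:onefactor}
\Bigl|\sum_\nu P_s(\nu)\hat\phi_\nu(k)-s\beta(k)\Bigr|\le\gamma,
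\end{equation}
where $\beta(k)=(Qv)^{-1}\sum_\nu u_\nu\hat\phi_\nu(k)$ does not depend on $s$, and $|\beta(k)|\le3$.

Next we pass to many variables. Let $N$ be large and such that all the numbers $NP_{\sigma_l}(\nu)$ are integers. Given $\sigma\in\Sigma$, let $(\nu_{lj})_{l\le d,\,j\le N}$ be a uniformly random array in whose $l$th row each $\nu$ occurs exactly $NP_{\sigma_l}(\nu)$ times. On $\T^{dN}$ define
\[
\Lambda_\sigma=\mathbb E\prod_{l,j}\phi_{\nu_{lj}}(t_{lj}),\qquad Y_l=\frac1N\sum_ju(t_{lj}).
\]
Then $\Lambda_\sigma$ has mean $1$, and $Y_l=\sigma_l$ near $\supp\Lambda_\sigma$.

Let $\mathbf k=(k_{lj})$ be a nonzero frequency. Let $\alpha_l$ be the number of nonzero entries in its $l$th row, and let $\beta(\mathbf k)$ be the product of $\beta(k_{lj})$ over all nonzero entries. Thus $|\beta(\mathbf k)|\le3^{|\alpha|}$. If $N$ is large enough, then for all $\mathbf k\ne0$ and $\sigma\in\Sigma$,
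\begin{equation}\label{eq:manyfactors}
|\hat\Lambda_\sigma(\mathbf k)-\sigma^\alpha\beta(\mathbf k)|\le2\gamma.
\end{equation}
To see this, note that $\hat\Lambda_\sigma(\mathbf k)=\mathbb E\prod\hat\phi_{\nu_{lj}}(k_{lj})$, and fix $L$ with $r^L,(3/10)^L<\gamma$. If $|\alpha|>L$, both terms in \eqref{eq:manyfactors} are below $\gamma$ in modulus. Suppose $|\alpha|\le L$. As $N\to\infty$, the joint law of any $L$ entries of the array tends to that of independent entries with laws $P_{\sigma_l}$, uniformly in their positions. So for large $N$, $\hat\Lambda_\sigma(\mathbf k)$ is within $\gamma$ of a product of $|\alpha|$ sums of the form in \eqref{eq:onefactor}. These sums and their approximations all have modulus at most $1/2$. So the product is within $|\alpha|2^{1-|\alpha|}\gamma\le\gamma$ of $\sigma^\alpha\beta(\mathbf k)$.

Finally, obtain $\lambda_\sigma(t)$ and $X_l(t)$ from $\Lambda_\sigma$ and $Y_l$ by substituting $Mt,M^2t,\dots,M^{dN}t$ for the variables, where $M>n$. Then (1) and (2) hold. For any smooth $H$ on $\T^{1+dN}$,
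\[
\limsup_{M\to\infty}\|H(t,Mt,\dots,M^{dN}t)\|\le\sup|\hat H|.
\]
Indeed, for a trigonometric polynomial, distinct frequencies stay distinct once $M$ is large, and the general case follows because $\hat H$ is summable. Apply this to $H=\sum_\sigma h_\sigma(t_0)(\Lambda_\sigma-1)$. By \eqref{eq:manyfactors} and the choice of $\gamma$, (3) holds for all large $M$.
\end{proof}

\section{An eloquent set}

\begin{theorem}\label{thm:main}
There are a compact $M$-set $K\subseteq\T$ and a real $p$ with the following property. For every $M$-set $E\subseteq K$ there is a real $q$ such that for every $z\ge_Tq$, some $x\in E$ satisfies $x\oplus p\equiv_Tz$.
\end{theorem}

\begin{remark}
No regularity is assumed of $E$. Equivalently, any subset of $K$ that omits arbitrarily large degrees relative to $p$ is a $U$-set.
\end{remark}

The theorem rests on the following lemma, which provides countably many binary trees of functions.

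\begin{lemma}\label{lem:trees}
There are a compact set $K$, positive integers $m_n$, and smooth functions $g_n$ and $b_{n,j,w}$, for $n\ge1$, $1\le j\le m_n$ and $w\in2^{<\omega}$, such that:
\begin{enumerate}
\item $K$ supports a nonzero pseudofunction, and $\mathcal H^{1/3}(K)=0$;
\item $\|g_n\|_A\le21$, $\hat g_n(0)=1$, and $\hat g_n(k)=0$ for $0<|k|\le n$;
\item $g_n=\sum_jb_{n,j,\emptyset}$ near $K$;
\item $\|b_{n,j,we}-b_{n,j,w}\|_A\le2^{-|w|}/(8m_n)$ for $e<2$; and
\item Each $b_{n,j,w}$ is locally constant near $K$, and if $V_{n,j,w}=\{x\in K:b_{n,j,w}(x)\ne0\}$, then $V_{n,j,w0}$ and $V_{n,j,w1}$ are disjoint subsets of $V_{n,j,w}$.
\end{enumerate}
\end{lemma}

We write $c$ for a pair $(n,j)$. The sets $V_{c,w}$ are clopen in $K$. For $z\in2^\omega$, let
\[
K_{c,z}=\bigcap_lV_{c,z\upharpoonright l}
\]
be the compact set of points that code $z$ in the tree $c$.

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Lemma~\ref{lem:trees}]
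By (1) and Fact~\ref{fact:pf}, $K$ is an $M$-set. Call an open arc \emph{rational} if its endpoints are in $2\pi\mathbb Q$. Let $p$ list, for each $c$ and $w$, a finite union of rational arcs whose intersection with $K$ is $V_{c,w}$. By (5), if $x\in K_{c,z}$ then $z\le_Tx\oplus p$.

Let $E\subseteq K$ be an $M$-set, and let $S$ be a nonzero series that converges to $0$ outside $E$. By Fact~\ref{fact:pf}, $S$ is a pseudofunction supported in $K$. By (4), the limit $b_{c,z}=\lim_lb_{c,z\upharpoonright l}$ exists in $A$, and
\begin{equation}\label{eq:drift}
\|b_{c,z}-b_{c,\emptyset}\|_A\le\frac1{4m_n}.
\end{equation}

\begin{claim}\label{clm:survive}
There is a $c$ such that for every $z$, the pseudofunction $b_{c,z}S$ is nonzero and is supported in $K_{c,z}$.
\end{claim}

\begin{proof}
By (2), and since $\hat S$ vanishes at infinity, $\widehat{g_nS}(k)\to\hat S(k)$ for each $k$. Fix $n$ with $\|g_nS\|>\|S\|/2$. By (3), there is a $c=(n,j)$ with $\|b_{c,\emptyset}S\|>\|S\|/(2m_n)$. By \eqref{eq:drift}, $\|b_{c,z}S\|>\|S\|/(4m_n)$ for every $z$.

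If $l'\ge l$, then $b_{c,z\upharpoonright l'}$ vanishes near $K\setminus V_{c,z\upharpoonright l}$, by (5). So $b_{c,z\upharpoonright l'}S$ is supported in the compact set $V_{c,z\upharpoonright l}$, and so is the limit $b_{c,z}S$.
\end{proof}

Fix this $c$. Let $q$ compute $p$, the coefficients of $S$, and arbitrarily good approximations in $A$ to the functions $b_{c,w}$ by trigonometric polynomials with rational coefficients.

\begin{claim}\label{clm:point}
For every $z\in2^\omega$ there is an $x\in E\cap K_{c,z}$ with $x\le_Tz\oplus q$.
\end{claim}

\begin{proof}
Let $F=\supp b_{c,z}S$. A rational arc $I$ meets $F$ if and only if $\psi b_{c,z}S\ne0$ for some trapezoid function $\psi$ with corners in $2\pi\mathbb Q$ and support in $I$. The coefficients of $\psi b_{c,z}S$ are computable from $z\oplus q$, uniformly in $\psi$. So the set of rational arcs that meet $F$ is c.e.\ in $z\oplus q$.

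If $I$ meets $F$, then the partial sums of $S$ are not uniformly bounded on $I\cap F$. Otherwise Proposition~\ref{prop:unbounded}, applied to $g=\psi b_{c,z}$ with $\psi$ as above, would give $\psi b_{c,z}S=0$.

Searching with the oracle $z\oplus q$, we can therefore find rational arcs $I_l$ that meet $F$, and integers $N_l$, such that $\overline{I_{l+1}}\subseteq I_l$, $|I_l|<2^{-l}$, and $|S_{N_l}|>l$ on $\overline{I_l}$. The arcs shrink to a point $x\in F\subseteq K_{c,z}$ with $x\le_Tz\oplus q$. The series $S$ diverges at $x$, so $x\in E$.
\end{proof}

If $z\ge_Tq$, then this point satisfies $x\oplus p\le_Tz\le_Tx\oplus p$, as required.
\end{proof}

Before proving the lemma, we note two consequences of Claim~\ref{clm:point}. Ivashev-Musatov~\cite{IM} showed that for every gauge function $h$, some $M$-set is $\mathcal H^h$-null. This fails inside $K$. Also, following Kechris, Louveau and Woodin~\cite{KLW}, call a $\sigma$-ideal of compact sets \emph{strongly calibrated} if whenever a compact set outside the ideal is the projection of a $G_\delta$ set $G\subseteq\T\times2^\omega$, some compact subset of $G$ has its projection outside the ideal. The closed $U$-sets are known to have the weaker property of calibration \cite{DSR,KL}.

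\begin{corollary}\label{cor:zfc}\leavevmode
\begin{enumerate}
\item There is a gauge function $h$ such that every $\mathcal H^h$-null subset of $K$ is a $U$-set.
\item The $\sigma$-ideal of closed $U$-sets is not strongly calibrated.
\end{enumerate}
\end{corollary}

\begin{proof}
By Claim~\ref{clm:point}, for every $M$-set $E\subseteq K$ there is a $c$ such that $E$ meets every $K_{c,z}$. Enumerate the pairs $c$ in order type $\omega$.

For (1), choose $r_l\downarrow0$ such that for each of the first $l$ pairs $c$, the sets $V_{c,w}$ with $|w|=l$ are more than $r_l$ apart. Choose a gauge $h$ with $h\ge2^{-l}$ on $(r_{l+1},r_l]$. For a fixed $c$ and small $r$, a set of diameter $r$ meets $K_{c,z}$ only for $z$ in a set of fair-coin measure at most $h(r)$. So $\mathcal H^h(E)\ge1$ for every $M$-set $E\subseteq K$.

For (2), let $G$ be the set of $(x,y)$ such that $x\in K$ and, for all $c$, $y(c)=1$ if and only if $x\in K_{c,0^\omega}$. This is a $G_\delta$ set with projection $K$. A compact subset of $G$ is the graph of a continuous function on a compact set $E$, so each $E\cap K_{c,0^\omega}$ is open in $E$. If $E$ were an $M$-set, then for some $c$ we could pick $x_l\in E\cap K_{c,0^l1^\omega}$ for all $l$. These points lie outside $K_{c,0^\omega}$ and accumulate in it, a contradiction.
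\end{proof}

We now build the trees.

\begin{proof}[Proof of Lemma~\ref{lem:trees}]
The pseudofunction will be a limit of smooth functions with decreasing supports. At each stage only finitely many of the $b$'s, the current leaves, need attention.

A \emph{configuration} consists of a smooth function $f$, a finite family $(b_s)_{s\in I}$ of smooth real functions, and positive rationals $\eta_s$, such that near $\supp f$ each $b_s$ takes only the values $0$ and $\eta_s$. Given positive numbers $\theta=(\theta_s)_{s\in I}$, the configuration is \emph{$\theta$-flat} if $\eta_s<\theta_s$ for all $s$, and
\begin{equation}\label{eq:flat}
\Bigl\|f\prod_{s\in R}b_s^2\Bigr\|<\prod_{s\in R}\theta_s^2\qquad\text{for all nonempty }R\subseteq I.
\end{equation}
Since $fb_s^{k+2}=\eta_s^kfb_s^2$, flatness implies
\begin{equation}\label{eq:powers}
\|fb^\alpha\|\le\theta^\alpha\qquad\text{if $\alpha\ne0$ and no entry of $\alpha$ equals $1$.}
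\end{equation}
Nothing is required of $\|fb_s\|$. Informally, the leaves behave like nonzero elements whose squares vanish, and this is what will allow us to split them. The first claim provides roots for new trees.

\begin{claim}\label{clm:plant}
For every $\eps>0$ there is an $m$ such that the following holds for all $n$ and all sufficiently small rational $\eta>0$. There are smooth real functions $g,b_1,\dots,b_m$ and a smooth $\kappa$ such that:
\begin{itemize}
\item $\|\kappa-1\|<\eps$;
\item $\|g\|_A\le21$, $\hat g(0)=1$, and $\hat g(k)=0$ for $0<|k|\le n$;
\item Near $\supp\kappa$, we have $g=\sum b_j$, and $b_j$ takes only the values $0$ and $2^{-j}\eta$; and
\item $\|\kappa\prod_{j\in R}b_j^2\|\le3\eta^{|R|}$ for all nonempty $R\subseteq\{1,\dots,m\}$.
\end{itemize}
\end{claim}

\begin{proof}
Let $\eta<1$ and $\eta_j=2^{-j}\eta$. For $y\in\prod_{j\le m}\{0,\eta_j\}$, let
\[
\sigma(y)=\frac{1-\sum y_j}{10},\qquad\rho(y)=\prod_j\rho_j(y_j),
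\]
where $\rho_j(\eta_j)=1/(m\eta_j)$ and $\rho_j(0)=1-1/(m\eta_j)$. The numbers $\sigma(y)$ are distinct, and the signed weights $\rho(y)$ sum to $1$. Writing $\Delta_jF(t)=(F(t+\eta_j)-F(t))/\eta_j$ and $F_k(t)=(1-t)^k$, we have
\[
\mu_k:=\sum_y\rho(y)\,(10\sigma(y))^k=\Bigl(\prod_j(1+\Delta_j/m)F_k\Bigr)(0).
\]
A product of $l$ distinct $\Delta_j$, applied to $F_k$ at $0$, is an average of $F_k^{(l)}$ over points of $[0,\eta]$. Hence
\[
|\mu_k|\le\sum_{l\le k}\binom ml\frac{1}{m^l}\frac{k!}{(k-l)!}\le2^k,
\qquad
\lim_{m\to\infty}\lim_{\eta\to0}\mu_k=\sum_{l\le k}(-1)^l\binom kl=0\quad(k\ge1).
\]
So we can fix $m$ such that $\sup_{k\ge1}(3/10)^k|\mu_k|<\eps/2$ for all small $\eta$.

Now give $y$ the weight $\rho(y)\prod_{j\in R}y_j^2$ instead. For $j\in R$, this replaces the operator $1+\Delta_j/m$ by $\eta_j/m$ times translation by $\eta_j$. So the corresponding $k$th moment is at most $\eta^{|R|}2^k$ in modulus, for every $k\ge0$.

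Apply Proposition~\ref{prop:values} with $d=1$ to all of these families of weights, regarded as constant functions, with error less than $\min\{\eps/2,\eta^m\}$. Let
\[
\kappa=\sum_y\rho(y)\lambda_{\sigma(y)},\qquad g=1-10X_1,\qquad b_j=G_j\circ X_1,
\]
where $G_j$ is any smooth real function with $G_j(\sigma(y))=y_j$ for all $y$. Near $\supp\lambda_{\sigma(y)}$ we have $b_j=y_j$ and $g=\sum y_j$. The required estimates follow from parts (1) and (3) of the proposition.
\end{proof}

The second claim writes one more bit into every tree.

\begin{claim}\label{clm:split}
Let $0<\tau\le1/40$, let $\delta=(\delta_s)_{s\in I}$ be rationals in $(0,1]$, and let $f,(b_s)_{s\in I}$ be a $\tau\delta$-flat configuration. For any positive $\theta'=(\theta'_{se})_{(s,e)\in I\times2}$ there is a $\theta'$-flat configuration $f',(b_{se})_{(s,e)\in I\times2}$ such that:
\begin{itemize}
\item $\supp f'\subseteq\supp f$ and $\|f'-f\|<\tau$;
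\item $\|b_{se}-b_s\|_A\le2\delta_s$; and
\item On $\supp f'$, we have $b_{s0}b_{s1}=0$, and $b_{s0}=b_{s1}=0$ wherever $b_s=0$.
\end{itemize}
\end{claim}

\begin{proof}
Let $\theta_s=\tau\delta_s$. The vector $(b_s)$ is locally constant near $\supp f$. So $f$ is a finite sum of smooth functions $f_v$ with disjoint supports, indexed by $v\in\prod_s\{0,\eta_s\}$, such that $(b_s)=v$ near $\supp f_v$. Let $B=1+\sum\|f_v\|$.

Let $\eta>0$ be a rational below all the $\theta_s$, to be made small. For $r\in[0,\theta_s]$, define signed weights of total mass $1$ on three points by
\[
\rho_r(\eta,0)=\rho_r(0,\eta)=\frac r\eta,\qquad\rho_r(0,0)=1-\frac{2r}\eta.
\]
Let $y=(y_{s0},y_{s1})_{s\in I}$ range over the choices of one of these points for each $s$, and put
\[
\rho_v(y)=\prod_s\rho_{v_s}(y_{s0},y_{s1}),\qquad\sigma(v,y)=\Bigl(\frac{y_{se}-v_s}{\delta_s}\Bigr)_{(s,e)\in I\times2}.
\]
The coordinates of $\sigma(v,y)$ are rational and at most $\tau$ in modulus. With functions $X_{se}$ and $\lambda_\sigma$ to be supplied by Proposition~\ref{prop:values}, we set
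\[
f'=\sum_{v,y}\rho_v(y)f_v\lambda_{\sigma(v,y)},\qquad b_{se}=b_s+\delta_sX_{se}.
\]
Near the support of the term indexed by $(v,y)$, we have $b_{se}=y_{se}$. If $v_s=0$, that term vanishes unless $y_{s0}=y_{s1}=0$. So this is a configuration, with all $\eta_{se}=\eta$. It remains to check the bound on $\|f'-f\|$ and flatness.

The moments of $\rho_r$ about the point $(r,r)$ are
\begin{align*}
\mu_{k,l}(r)&=\sum\rho_r(y_0,y_1)(y_0-r)^k(y_1-r)^l\\
&=(-r)^{k+l}+r\,\frac{(\eta-r)^k-(-r)^k}{\eta}(-r)^l+r\,\frac{(\eta-r)^l-(-r)^l}{\eta}(-r)^k.
\end{align*}
Hence
\[
|\mu_{k,l}(r)|\le(1+k+l)\theta_s^{k+l}\le(2\theta_s)^{k+l},\qquad\lim_{\eta\to0}\mu_{k,l}(r)=(1-k-l)(-r)^{k+l}.
\]
Let $h_\sigma$ be the sum of $\rho_v(y)f_v$ over the pairs with $\sigma(v,y)=\sigma$. Then $\sum h_\sigma=f$ and $\sum h_\sigma\lambda_\sigma=f'$. For a nonzero multi-index $\beta=(\beta_{se})$, write $\alpha_s=\beta_{s0}+\beta_{s1}$. We have
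\begin{equation}\label{eq:moment}
3^{|\beta|}\Bigl\|\sum_\sigma\sigma^\beta h_\sigma\Bigr\|=3^{|\beta|}\Bigl\|\sum_vf_v\prod_s\delta_s^{-\alpha_s}\mu_{\beta_{s0},\beta_{s1}}(v_s)\Bigr\|.
\end{equation}
This is at most $B(6\tau)^{|\beta|}$, whatever $\eta$ is. So it is below $36\tau^2$ for all $\beta$ outside a fixed finite set. For a fixed $\beta$, as $\eta\to0$ it tends to
\[
3^{|\alpha|}\,\|fb^\alpha\|\prod_s|1-\alpha_s|\,\delta_s^{-\alpha_s}.
\]
If some $\alpha_s$ equals $1$, this limit is $0$. If not, then $|\alpha|\ge2$, and by \eqref{eq:powers} the limit is at most $(6\tau)^{|\alpha|}\le36\tau^2$. Since $36\tau^2<\tau$, the supremum of \eqref{eq:moment} over $\beta\ne0$ is less than $\tau$ for all small $\eta$. Proposition~\ref{prop:values}(3), with a small enough error, then gives $\|f'-f\|<\tau$.

For flatness, let $R\subseteq I\times2$ be nonempty. The function $f'\prod_Rb_{se}^2$ is given by the same sum as $f'$, with $\rho_v(y)$ replaced by $\rho_v(y)\prod_Ry_{se}^2$. It vanishes if $R$ contains both $(s,0)$ and $(s,1)$ for some $s$. Otherwise, for each $(s,e)\in R$, the weight $\rho_{v_s}$ is replaced by a single point mass of size $\eta v_s\le\eta$, whose $(k,l)$ moment is at most $\eta\theta_s^{k+l}$ in modulus. So for this family the analogue of \eqref{eq:moment} is at most $B\eta^{|R|}(6\tau)^{|\beta|}$, for every $\beta$, including $\beta=0$. We include these finitely many families when we apply Proposition~\ref{prop:values}, and take the error below $\eta^{2|I|}$. Then
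\[
\Bigl\|f'\prod_{(s,e)\in R}b_{se}^2\Bigr\|\le3B\eta^{|R|}.
\]
As $B$ does not depend on $\eta$, the new configuration is $\theta'$-flat if $\eta$ was chosen small enough.
\end{proof}

We can now give the construction. Let $\tau_n=2^{-n}/40$. Once $m_n$ has been chosen, let $\delta_{n,j,w}=2^{-|w|}/(16m_n)$. At the start of stage $n\ge1$ we have a $\tau_n\delta$-flat configuration $f_n,(b_s)_{s\in I_n}$, where
\[
I_n=\{(n',j,w):1\le n'<n,\ 1\le j\le m_{n'},\ |w|=n-n'\}.
\]
We begin with $f_1=1$ and $I_1=\emptyset$. The inequalities \eqref{eq:flat} are strict and finite in number, and $\|h\kappa-h\|\le\|h\|_A\|\kappa-1\|$ for any smooth $h$. So if $\|\kappa-1\|$ is small enough, then multiplying the current function $f$ by a smooth $\kappa$ preserves flatness and moves $f$ by less than $\tau_n$. Stage $n$ has three steps.
\begin{itemize}
\item Multiply $f_n$ by such a $\kappa$ taken from Proposition~\ref{prop:thin}, with $\eps<1/n$. Call the result $f$.
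\item Multiply $f$ by such a $\kappa$ taken from Claim~\ref{clm:plant}. This defines $m_n=m$, $g_n=g$, and new leaves $b_{n,j,\emptyset}=b_j$. The choice of $\eta$ is made after that of $m_n$. For a set $R$ of old leaves and a nonempty set $R'$ of new ones,
\[
\Bigl\|f\kappa\prod_{s\in R\cup R'}b_s^2\Bigr\|\le3\eta^{|R'|}\Bigl\|f\prod_{s\in R}b_s^2\Bigr\|_A.
\]
So for small $\eta$, the enlarged configuration is $\tau_n\delta$-flat.
\item Apply Claim~\ref{clm:split} with $\tau=\tau_n$ and $\theta'=\tau_{n+1}\delta$, naming the children of $(n',j,w)$ as $(n',j,w0)$ and $(n',j,w1)$. This gives $f_{n+1}$ and the leaves indexed by $I_{n+1}$.
\end{itemize}

Let $K=\bigcap_n\supp f_n$. The supports decrease, and $\|f_{n+1}-f_n\|<3\tau_n$. So the $f_n$ converge to a pseudofunction $T$ supported in $K$. Since $\|T-1\|\le3/40$, we have $T\ne0$. The first step of each stage ensures that $\mathcal H^{1/3}(K)=0$, which gives (1). Items (2) and (3) come from Claim~\ref{clm:plant}. Items (4) and (5) come from Claim~\ref{clm:split} and the definition of a configuration.
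\end{proof}

\end{document}
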